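# Gaussian free field fluctuations and the area law for Coulomb gases in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the confined Coulomb gas in dimension $d\ge3$. Above a temperature that does not depend on the number of particles, we prove that linear statistics converge to the Gaussian free field, at every mesoscopic scale in the bulk and at the macroscopic scale up to the edge. In the same regime we prove the area law for the number variance. Both results come from a uniform spectral gap and a Debye–Hückel variance inequality. At every temperature, we prove the macroscopic bulk central limit theorem for most confining potentials.

## 1. Introduction

### Setting

Let $d\ge3$, and let $g$ be the multiple of $|x|^{2-d}$ with $-\Delta g=\delta_0$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^d)$ and
$$\mathcal E(\sigma)=\iint g(x-y)\,\sigma(dx)\sigma(dy)=\|\nabla g*\sigma\|^2 .$$
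The space $\dot H^1\subset L^{2d/(d-2)}$ is the completion of $C_c^\infty$ for the norm $\|\nabla f\|$.

The Coulomb gas in a potential $W$ is the law on $(\mathbb R^d)^N$ with density proportional to
$$\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iW(x_i)\Big).\tag{1.1}$$
Put $S(f)=\sum_if(x_i)$ and $\bar S(f)=S(f)-\mathbb ES(f)$. The one-point density $\rho$ is defined by $\mathbb ES(f)=\int f\rho$.

Call $V\in C^2(\mathbb R^d)$ *confining* if $V\to\infty$ at infinity and $e^{-V}$ is integrable. The gas *confined by $V$* is (1.1) with
$$W=V_N:=N^{2/d}V(N^{-1/d}\,\cdot).$$
Neighbouring particles are then at distance of order one, and fixed $\beta$ is the thermodynamic regime. The inverse temperature used by Chafaï, Hardy and Maïda [CHM] is a constant times $\beta N^{2/d-1}$.

We use the following standard facts [S2, Ch. 2]. The functional $I(\nu)=\frac12\mathcal E(\nu)+\int V d\nu$ has a unique minimizer among probability measures. It has a bounded, compactly supported density $\mu$. It is characterized by the existence of a constant $c_V$ such that $\zeta=V+g*\mu-c_V$ is nonnegative and vanishes on $\operatorname{supp}\mu$. Put
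$$\Sigma=\{\zeta=0\},\qquad \mathcal B=\operatorname{int}\Sigma\cap\{\Delta V>0\}.$$
On the *bulk* $\mathcal B$ we have $\mu=\Delta V$.

Given centres $a_N$ and scales $L=L_N$, put
$$\varphi_N=\varphi\big((\cdot-a_N)/L\big),\qquad Y_N(\varphi)=\beta^{1/2}L^{1-d/2}\,\bar S(\varphi_N).$$
The *macroscopic scale* is $a_N=0$, $L=N^{1/d}$.

### Previous results

The paper [CHM] proves concentration of the empirical measure and remarks that for $d\ge3$ "the fluctuations remain largely unexplored".

*Smooth statistics.* In the plane, convergence to the Gaussian free field is known at all temperatures [LS, BBNY]. For $d\ge3$ and fixed $\beta$, the best result I know is due to Serfaty [S1], building on [AS]. She bounds smooth bulk fluctuations by $O(L^{d-2})$, which is the square of the expected order. Her central limit theorem for $d\ge3$ is conditional on a no-phase-transition assumption and on an unproved error rate for the free energy.

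*Counting statistics.* Martin and Yalcin [MY] and Jancovici, Lebowitz and Manificat [JLM] predicted that the number of particles in a ball of radius $R$ has variance of order $R^{d-1}$, with Gaussian tails up to deviations of order $R^{d-1}$. Leblé [L] proved that the variance is $o(R^2)$ in the plane. Chatterjee [Ch] treated a hierarchical model. For $d=3$, Lachièze-Rey [LR] obtained $O(R^2\log R)$ at all temperatures, after averaging over the centre and, for finite $N$, on a restricted range of scales.

*High temperature.* Brydges and Federbush [BF] and Imbrie [I] proved exponential clustering, by cluster expansions, for particular grand-canonical states in dimension three. These results do not cover the confined canonical gas. Boursier and Leblé [BL] recently established a fluid phase in the plane. For $d\ge3$, uniform Poincaré inequalities (for Langevin dynamics) are known in the mean-field regime where $\beta N^{2/d}$ is small [BM, GLNW].

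### New results

There is $\beta_0=\beta_0(d)>0$ for which Theorems 1–3 hold.

**Theorem 1 (Gaussian free field).** *Let $V$ be confining with $\Delta V\le1$, and fix $0<\beta\le\beta_0$.*

*(a) Suppose $L\to\infty$, $L=o(N^{1/d})$ and $N^{-1/d}a_N\to u_0\in\mathcal B$. Then for every $\varphi\in\dot H^1$,*
$$Y_N(\varphi)\Rightarrow\mathcal N(0,\|\nabla\varphi\|^2).$$

*(b) At the macroscopic scale, the same holds for $\varphi$ in the $\dot H^1$-closure of $C_c^\infty(\mathcal B)$.*

*(c) Suppose $\Sigma$ is the closure of a Lipschitz open set and $\mu>0$ a.e. on $\Sigma$. At the macroscopic scale, for every $\varphi\in\dot H^1$, $Y_N(\varphi)$ converges to a centred Gaussian with variance*
$$\min\{\|\nabla\psi\|^2:\ \psi\in\dot H^1,\ \psi-\varphi\text{ is a.e. constant on }\Sigma\}.$$

*In each case the variances also converge.*

Joint convergence follows by linearity. Taking $\varphi=g*\chi$ in (a) shows that the rescaled, centred electric potential converges to the Gaussian free field. The bound $\Delta V\le1$ is a normalization: if $\Delta V\le M$, a dilation turns the hypothesis into $\beta M^{1-2/d}\le\beta_0$.

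For the next statement, define
$$[f]^2=\inf\{\|f_1\|^2+\beta^{-1}\|\nabla f_2\|^2:\ f=f_1+f_2,\ f_1\in L^2,\ f_2\in\dot H^1\}.$$
For $f\in L^2$ this equals $(2\pi)^{-d}\int\frac{|\xi|^2}{\beta+|\xi|^2}|\hat f|^2$, the variance predicted by Debye–Hückel theory at unit density. Let $\operatorname{Var}_i$ denote the conditional variance given $(x_j)_{j\ne i}$.

**Theorem 2 (spectral gap and Debye–Hückel inequality).** *Let $\beta\le\beta_0$ and $N\ge2$. Let $W\in C^2$ satisfy $\Delta W\le1$ and $e^{-\beta W}\in L^1$. Under (1.1), with $C=C(d)$:*

*(a) Every symmetric $F\in L^2(\mathbb P)$ satisfies*
$$\operatorname{Var}F\le\big(1+C\beta^{d/(d-2)}\big)\sum_i\mathbb E\operatorname{Var}_iF.$$

*(b) $\operatorname{Var}S(f)\le C[f]^2$ for all $f\in L^2+\dot H^1$.*

*(c) If moreover $|f|\le1$, or if $f\in C_c^2$ and $|\Delta f|\le\beta$, then $\log\mathbb Ee^{\bar S(f)}\le C[f]^2$.*

No convexity is assumed, and $f$ need not be supported in the bulk. For a given test function, (c) is a sub-Gaussian bound without the additive error terms of [CHM].

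**Theorem 3 (area law).** *(a) In the setting of Theorem 2, every set $\Omega$ of finite volume and perimeter satisfies*
$$\operatorname{Var}S(1_\Omega)\le C\beta^{-1/2}\operatorname{Per}(\Omega).$$

*(b) In the setting of Theorem 1, let $D\subset\mathcal B$ be compact. There are $c,C>0$, depending on $\beta,V,D$, such that the following holds. Let $N,R\ge C$, and let $B=B(a,R)$ with $B(a,R+1)\subset N^{1/d}D$. Then, for either sign and $0\le t\le cR^{d-1}$,*
$$c\,e^{-Ct^2/R^{d-1}}\le\mathbb P\big(\pm\bar S(1_B)\ge t\big)\le e^{-ct^2/R^{d-1}}.$$
*In particular $\operatorname{Var}S(1_B)\asymp R^{d-1}$.*

The last theorem has no smallness assumption. It covers every fixed $\beta$, as well as the scaling of [CHM].

**Theorem 4 (all temperatures, most potentials).** *Let $V$ be confining, and let $\beta=\beta_N$ satisfy $\beta_NN^{2/d}\to\infty$. Let $E\subset C_c^\infty(\mathcal B)$ be a finite-dimensional space. Consider the bounded open neighbourhood of zero*
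$$O=\{\chi\in E:\Delta(V+\chi)>0\text{ on }\mathcal B\}.$$
*For the gas confined by $V+\chi$, at the macroscopic scale, let $d_N(\chi)$ be the bounded Lipschitz distance between the law of $(Y_N(\varphi))_{\varphi\in E}$ and the centred Gaussian law with variance $\|\nabla\varphi\|^2$. Then $d_N\to0$ in Lebesgue measure on $O$.*

All statistics here are centred at their expectations. The central limit theorem for a prescribed potential at low temperature remains open.

### Method

We use a Bochner identity for the dynamics that resamples one particle at a time. This method goes back to [BCDP]; see [CL] for a recent version with a fixed number of particles. Kondratiev, Kuna and Ohlerich [KKO] observed that it gives a spectral gap when $1-e^{-\beta g}$ is positive definite.

For the Coulomb kernel, positive definiteness fails by a small amount, and the error is multiplied by an unbounded conditional density. The main new step, Lemma 2.2, absorbs this error into the second-order term of the identity. Its proof uses isotropic averaging, as in the density bounds of Thoma [T]. The positive Coulomb energy left in the identity then gives the variance bound, with the asymptotically sharp constant.

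Sections 8 and 9 use changes of variables in the spirit of Mermin [M] and [LS].

## 2. Conditional densities

In Sections 2–4 we assume $\beta\le\beta_0$, and constants depend only on $d$ unless indicated. Put
$$k=e^{-\beta g},\qquad K=1-k,\qquad \ell=\beta^{-1/2}\ge1 .$$
Thus $0\le K\le\beta g$. An *admissible weight* is an integrable function
$$w=e^{h-\beta W}\prod_{j=1}^nk(\cdot-y_j),\qquad W\in C^2,\quad\Delta W\le2,\quad |h|\le2,$$
with $h$ Borel and $n\ge0$. The gas with weight $w$ has density proportional to $\prod_{i<j}k(x_i-x_j)\prod_iw(x_i)$.

We work with all such gases. Conditioning one particle to be at $y$ leaves a gas of $N-1$ particles with the admissible weight $wk(\cdot-y)$.

For a finite configuration $Z$, let $Z(B)$ be its number of points in $B$. Let $p_Z$ be the probability density proportional to $w\prod_{x\in Z}k(\cdot-x)$. This is the conditional density of one particle when the others form $Z$.

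Fix a smooth radial probability density $\eta_1$ supported in $\{1/2\le|x|\le1\}$, and put $\eta=\ell^{-d}\eta_1(\cdot/\ell)$. By Newton's theorem, $g*\eta\le\min(g,g(\ell/2))$, and $g*\eta=g$ outside $B(0,\ell)$. Hence
$$g-g*\eta\ge c\,\ell^{2-d}1_{B(0,\ell/4)},\qquad\int(g-g*\eta)\le C\ell^2.\tag{2.1}$$
We also use the identity $\eta*u-u=(g-g*\eta)*\Delta u$, and the elementary bound
$$g*p\le C\|p\|_\infty^{1-2/d}\quad\text{for probability densities }p.\tag{2.2}$$

**Lemma 2.1.** *For all $Z,x,y$,*
$$p_Z(y)\le C\exp\big(-c\,\ell^{-d}Z(B(y,\ell/4))\big)\,(\eta*p_Z)(y).\tag{2.3}$$
*Moreover $p_Z\le C\ell^{-d}$, $\beta g*p_Z\le\frac12$, and*
$$p_{Z+x}\le2p_Z,\qquad p_Z\le C\,\eta*p_{Z+x}.\tag{2.4}$$

*Proof.* Let $u=\log p_Z-h$. By (2.1) and $\beta\ell^2=1$,
$$u(y)\le\eta*u(y)+C-c\,\ell^{-d}Z(B(y,\ell/4)).$$
Jensen's inequality gives (2.3), and hence $p_Z\le C\ell^{-d}$. By (2.2), $\beta g*p_Z\le C\ell^{-d}\le1/2$ if $\beta_0$ is small.

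It follows that $k*p_Z\in[1/2,1]$. The formula $p_{Z+x}=p_Z\,k(\cdot-x)/(k*p_Z)(x)$ gives $p_{Z+x}\le2p_Z$. It also gives $p_Z\le Cp_{Z+x}$ at distance at least $\ell/4$ from $x$.

If $|y-x|\ge\ell/4$, use this comparison at $y$ and then (2.3) for $Z+x$. Otherwise use (2.3) for $Z$ first, and note that the support of $\eta(y-\cdot)$ is at distance at least $\ell/4$ from $x$. ∎

From now on, $X'=(x_2,\dots,x_N)$ and $X=(x_3,\dots,x_N)$.

**Lemma 2.2 (weighted density bound).** *Let $N\ge1$. Let $\Phi(x_1,\dots,x_N)$ be symmetric and let $G$ be a function of $X'$, both square integrable. Then*
$$\sup_y\,N\,\mathbb E[p_{X'}(y)G^2]\le C\,\mathbb E\Phi^2+CN\,\mathbb E(\Phi-G)^2 .$$

*Proof.* Put $A(y)=N\mathbb E[p_{X'}(y)G^2]$ and $M=\sup A$. Then $M$ is finite because $p_{X'}$ is bounded. By (2.3), $A\le C\eta*A$. By covering, some ball $B$ of radius $\ell/8$ satisfies $\int_BA\ge c_1M\ell^d$.

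For $y\in B$ we have $B\subset B(y,\ell/4)$. So (2.3) gives
$$N\mathbb E\big[p_{X'}(y)G^2\,1_{X'(B)>T\ell^d}\big]\le Ce^{-cT}M.$$
Choose $T=T(d)$ so that the integral of this bound over $B$ is at most $c_1M\ell^d/2$. Since $p_{X'}$ is the conditional density of $x_1$,
$$\tfrac12c_1M\ell^d\le N\mathbb E\big[G^2\,1_{x_1\in B}\,1_{X'(B)\le T\ell^d}\big].$$
Use $G^2\le2\Phi^2+2(\Phi-G)^2$. With $n_B=S(1_B)$, symmetry gives
$$N\mathbb E\big[\Phi^21_{x_1\in B}1_{X'(B)\le T\ell^d}\big]=\mathbb E\big[\Phi^2n_B1_{n_B\le T\ell^d+1}\big]\le(T\ell^d+1)\,\mathbb E\Phi^2 .$$
Divide by $\ell^d\ge1$. ∎

Taking $\Phi=G=1$ bounds $\rho$. Doing the same after conditioning on one particle bounds the two-point density $\rho_2$. Thus
$$\rho\le C,\qquad\rho_2\le C.\tag{2.5}$$

**Lemma 2.3.** *For every integer $j\ge1$,*
$$\mathbb E(Np_{X'}(y))^j\le C_j\,\rho(y),\qquad\mathbb E(Np_X(y))^j\le C_j\,\eta*\rho(y).$$

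*Proof.* We prove the first bound by induction on $j$, for all $N$ and all admissible weights. It is clear if $j=1$ or $N=1$. Otherwise write
$$\mathbb E(Np_{X'}(y))^{j+1}=\rho(y)\,\mathbb E\big[(Np_{X'}(y))^j\mid x_1=y\big].$$
By (2.4), $p_{X'}\le2p_X\le C\eta*p_{X+y}$. Given $x_1=y$, the function $p_{X+y}$ is the one-particle conditional density of an admissible gas of $N-1$ particles. Jensen's inequality, the induction hypothesis and (2.5) bound the conditional expectation by a constant.

The second bound follows from $p_X\le C\eta*p_{X'}$. ∎

## 3. The spectral gap

### The kernel

The function $K$ is smooth, and $-\Delta K=\beta\gamma$ with $\gamma=\beta k|\nabla g|^2\ge0$. Computing the flux at infinity shows that $\int\gamma=1$. Therefore $K=\beta\,g*\gamma$. For $\sigma\in L^1\cap L^2$, Plancherel's theorem gives
$$\int\sigma\,(K*\sigma)\le\beta\,\mathcal E(\sigma),\qquad\|\nabla K*\sigma\|^2\le\beta^2\mathcal E(\sigma).\tag{3.1}$$

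By scaling, $\hat\gamma(\xi)=\hat\gamma_1(\beta^{1/(d-2)}\xi)$ for a radial probability density $\gamma_1$ that does not depend on $\beta$. The function $\hat\gamma_1$ is real, bounded, continuous, and equal to $1$ at the origin. So $\hat\gamma_1(\xi)+C_1|\xi|^2\ge1/2$ for some $C_1=C_1(d)$. Put $\varepsilon=\beta^{d/(d-2)}$. Then
$$\omega(\xi):=\frac{\beta\hat\gamma(\xi)}{|\xi|^2}+C_1\varepsilon\ge\frac{\beta}{2|\xi|^2},\qquad\lim_{\xi\to0}|\xi|^2\omega(\xi)=\beta.\tag{3.2}$$
Define a positive quadratic form and its dual:
$$\mathcal K(\sigma)=\int\sigma(K*\sigma)+C_1\varepsilon\|\sigma\|^2=\int\omega|\hat\sigma|^2\frac{d\xi}{(2\pi)^d},$$
$$\|f\|_*^2=\int\frac{|\hat f|^2}{\omega}\frac{d\xi}{(2\pi)^d}\le\frac2\beta\|\nabla f\|^2 .$$

### The Bochner inequality

Let $Q_iF=F-\mathbb E[F\mid(x_j)_{j\ne i}]$ and $\mathcal L=\sum_iQ_i$. Put
$$\mathcal D(F)=\mathbb E[F\mathcal LF]=\sum_i\mathbb E\operatorname{Var}_iF.$$
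The $Q_i$ are orthogonal projections. So for symmetric $F$,
$$\mathbb E(\mathcal LF)^2=\mathcal D(F)+N(N-1)\,\mathbb E[Q_1F\,Q_2F].\tag{3.3}$$

The following objects depend on $X$:
$$p=p_X,\qquad q=K*p,\qquad\kappa=1-q,\qquad z=\int p\kappa.$$
By Lemma 2.1, $\kappa$ and $z$ lie in $[1/2,1]$. Given $X$, the pair $(x_1,x_2)$ has density $p(x)p(y)k(x-y)/z$. Each coordinate has density $p\kappa/z$.

For symmetric $F\in L^2(\mathbb P)$, write
$$\mathbb E[F\mid X,x_2=y]=F_0(X)+G_X(y),\qquad\text{where }\int G_X\,p=0.$$
Put $\sigma=pG_X$. Almost surely, $\sigma\in L^1\cap L^2$ and $\int\sigma=0$.

**Proposition 3.1.** *For symmetric $F\in L^2(\mathbb P)$,*
$$\mathbb E(\mathcal LF)^2\ge(1-C\varepsilon)\,\mathcal D(F)+N(N-1)\,\mathbb E[\mathcal K(\sigma)/z].$$

*Proof.* Put $G_i=G_X(x_i)$ and $\Theta=F-F_0-G_1-G_2$. By symmetry,
$$Q_1F=\Theta+G_1,\qquad Q_2F=\Theta+G_2.\tag{3.4}$$
Since $Q_1F$ is orthogonal to $G_2$, we have $\mathbb E[\Theta G_2]=-\mathbb E[G_1G_2]$. The same holds for $\mathbb E[\Theta G_1]$. Using $k=1-K$ and $\int\sigma=0$, we get
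$$\mathbb E[Q_1FQ_2F]=\mathbb E\Theta^2-\mathbb E[G_1G_2]=\mathbb E\Theta^2+\mathbb E\frac{\mathcal K(\sigma)}z-C_1\varepsilon\,\mathbb E\frac{\|\sigma\|^2}z.\tag{3.5}$$

It remains to bound the last term. By (2.4),
$$\mathbb E\frac{\|\sigma\|^2}z=\mathbb E\frac{p(x_2)G_2^2}{\kappa(x_2)}\le C\,\mathbb E\big[(\eta*p_{X+x_2})(x_2)\,G_2^2\big].$$
Condition on $x_2=y$. Then $(x_1,X)$ is an admissible gas of $N-1$ particles, in which $x_1$ has conditional density $p_{X+y}$. The function $\Phi=Q_2F$ is symmetric in these particles. The function $G=G_X(y)$ does not depend on $x_1$, and $\Phi-G=\Theta$.

Apply Lemma 2.2 to this gas and average over $y$. Since $\mathcal D(F)=N\mathbb E(Q_2F)^2$, we obtain
$$N(N-1)\,\mathbb E\frac{\|\sigma\|^2}z\le C\,\mathcal D(F)+CN(N-1)\,\mathbb E\Theta^2.$$
Insert this in (3.5) and (3.3). For small $\beta_0$, the coefficient of $\mathbb E\Theta^2$ is nonnegative. ∎

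The operator $\mathcal L$ is bounded, self-adjoint and nonnegative on symmetric functions. Its kernel consists of the constants, because the density of the gas is positive a.e. Proposition 3.1 gives $\mathcal L^2\ge(1-C\varepsilon)\mathcal L$. By the spectral theorem, the spectral gap is at least $1-C\varepsilon\ge1/2$.

This proves Theorem 2(a) for all admissible weights. In particular,
$$\operatorname{Var}S(f)\le2\int f^2\rho\le C\|f\|^2.\tag{3.6}$$

## 4. The Debye–Hückel inequality

**Proposition 4.1.** *For $f\in C_c^\infty$, put $t_X=qf-K*(pf)$. Then*
$$\operatorname{Var}S(f)\le\frac N{N-1}\,\mathbb E\frac{\|f-t_X\|_*^2}{z},\tag{4.1}$$
$$\mathbb E\|\nabla t_X\|^2\le C\beta N^{2/d-1}\|\nabla f\|^2.\tag{4.2}$$

*Proof.* By the spectral gap, there is a symmetric $F$ with $\mathcal LF=\bar S(f)$. Use (3.4), the relation $\mathbb E[f(x_2)Q_1F]=0$, and symmetry:
$$\operatorname{Var}S(f)=N\,\mathbb E[f(x_2)Q_2F]=N\,\mathbb E\big[G_2\,(f(x_2)-f(x_1))\big].$$
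We have
$$\int p(x)k(x-y)(f(y)-f(x))\,dx=f(y)-t_X(y)-\int pf .$$
Since $\int\sigma=0$, the constant $\int pf$ drops out. Hence
$$\operatorname{Var}S(f)=N\,\mathbb E\Big[\frac1z\int\sigma(f-t_X)\Big]\le N\Big(\mathbb E\frac{\mathcal K(\sigma)}z\Big)^{1/2}\Big(\mathbb E\frac{\|f-t_X\|_*^2}z\Big)^{1/2}.$$
Proposition 3.1 gives $N(N-1)\mathbb E[\mathcal K(\sigma)/z]\le\operatorname{Var}S(f)$. This proves (4.1).

For (4.2), recall that $0\le q\le1$ and $-\Delta q=\beta\gamma*p$. Integration by parts gives
$$\|\nabla(qf)\|^2=\int q^2|\nabla f|^2+\int f^2q(-\Delta q)\le\beta\int(g*p)|\nabla f|^2+\beta\int f^2(\gamma*p).$$
By (3.1), the inequality $2f(x)f(y)\le f(x)^2+f(y)^2$, and Lemma 2.1,
$$\|\nabla K*(pf)\|^2\le\beta^2\int f^2p\,(g*p)\le\beta\int f^2p.$$
The probability density $\bar p=\mathbb Ep$ is at most $C/N$ by Lemma 2.3. So $\|g*\bar p\|_\infty$, $\|\bar p\|_{d/2}$ and $\|\gamma*\bar p\|_{d/2}$ are all at most $CN^{2/d-1}$. Take expectations and apply the Hölder and Sobolev inequalities. ∎

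**Proof of Theorem 2(b,c).** Proposition 4.1 gives $\operatorname{Var}S(f)\le C\beta^{-1}\|\nabla f\|^2$ for $f\in C_c^\infty$. This extends to $\dot H^1$, on which $f\mapsto S(f)\in L^2(\mathbb P)$ is continuous because $\rho\in L^{d/2}$. Together with (3.6), this proves (b) for all admissible weights.

Let $\operatorname{Var}^{(s)}$ denote variance for the weight $we^{sf}$. Taylor's formula gives
$$\log\mathbb Ee^{\bar S(f)}=\int_0^1(1-s)\operatorname{Var}^{(s)}S(f)\,ds.\tag{4.3}$$
Under either hypothesis in (c), these weights are admissible. So (c) follows from (b). ∎

The same proof gives (c) for the weight $e^{h-\beta W}$ whenever $|h|\le1$.

## 5. The asymptotic variance

In Sections 5–7, $\beta\le\beta_0$ is fixed and $N\to\infty$. Constants may now depend on $\beta$, $V$ and the test functions.

**Proposition 5.1.** *Take any sequence of admissible weights, any centres $a_N$, and scales $L\to\infty$ with $L\le N^{1/d}$. For $\varphi\in C_c^\infty$,*
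$$\limsup\operatorname{Var}Y_N(\varphi)\le\|\nabla\varphi\|^2.\tag{5.1}$$
*Suppose also that $\rho(a_N+L\,\cdot)\to m$ weak-star in $L^\infty$. Let $\nu=\alpha m$, where $\alpha$ is bounded with compact support and $\int\nu=0$. Then*
$$\liminf\operatorname{Var}Y_N(\varphi)\ge2\int\varphi\nu-\mathcal E(\nu).\tag{5.2}$$

*Proof.* **Step 1: preliminary estimates.** By Jensen's inequality and Lemma 2.3,
$$\mathbb E(N\|p\|^2)^2\le N^2\int\mathbb Ep^3\le C.$$
Splitting $g$ at distance $N^{1/d}$ gives $N^{1-2/d}\mathcal E(p)\le C(1+N\|p\|^2)$. Thus
$$N^{1-2/d}\mathcal E(p)\text{ is bounded in }L^2(\mathbb P).\tag{5.3}$$
Since $1-z\le\beta\mathcal E(p)$, we have $z\to1$ in probability. By interpolation, $\|p\|_{d/2}$ is bounded and tends to $0$ in probability. Finally, $\sup_y\mathbb Eq(y)\le\beta\|g*\bar p\|_\infty\to0$.

**Step 2: the upper bound.** By (3.2) and dominated convergence,
$$\beta L^{2-d}\|\varphi_N\|_*^2=\int\frac{\beta L^2}{\omega(\xi/L)}|\hat\varphi(\xi)|^2\frac{d\xi}{(2\pi)^d}\longrightarrow\|\nabla\varphi\|^2.$$
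For $f=\varphi_N$, (4.2) gives $\mathbb E\|t_X\|_*^2=o(L^{d-2})$. Since $\mathbb Ez^{-1}\to1$, (4.1) gives (5.1).

**Step 3: a law of large numbers for conditional densities.** Put
$$r(u)=Np(a_N+Lu),\qquad r'(u)=Np_{X+x_1}(a_N+Lu).$$
By Lemma 2.3, all their moments are bounded uniformly in $u$ and $N$. We claim that for every bounded $\chi$ with compact support and every $j<\infty$,
$$\int r\chi\to\int m\chi\quad\text{and}\quad\int r'\chi\to\int m\chi\qquad\text{in }L^j(\mathbb P).\tag{5.4}$$
By the conditional law of $(x_1,x_2)$, Step 1 and the moment bounds,
$$L^{-d}\,\mathbb ES(\chi_N)=\mathbb E\,\frac1z\int r(u)\kappa(a_N+Lu)\chi(u)\,du=\mathbb E\int r\chi+o(1),$$
$$L^{-2d}\,\mathbb ES(\chi_N)^2=\mathbb E\,\frac1z\iint(r\chi)(u)(r\chi)(v)\,k(L(u-v))\,du\,dv+o(1)=\mathbb E\Big(\int r\chi\Big)^2+o(1).$$
By (3.6), $L^{-d}S(\chi_N)\to\int m\chi$ in $L^2(\mathbb P)$. Hence $\int r\chi$ has the same limit in $L^2$. The moment bounds extend this to every $L^j$.

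For $r'$, note that $p_{X+x_1}(y)=p(y)k(y-x_1)/\kappa(x_1)$. By (2.2), $\sup_y\mathbb EK(y-x_1)\to0$. Also $\mathbb E[1-\kappa(x_1)]\le2\mathbb E[1-z]\to0$. So $r'(u)-r(u)\to0$ in every $L^j$, uniformly in $u$. This proves (5.4).

**Step 4: a trial function.** Take $F=S(\alpha_N)$. By (5.4), $\int\nu=0$ and $L^d\le N$,
$$\mathbb E[\bar S(\varphi_N)\mathcal LF]=\int\rho\,\varphi_N\alpha_N-\frac{L^{2d}}N\,\mathbb E\Big[\int r'\varphi\int r'\alpha\Big]=L^d\Big(\int\varphi\nu+o(1)\Big).\tag{5.5}$$

To estimate $\mathbb E(\mathcal LF)^2$, put
$$\alpha^0=\alpha_N-\int p\,\alpha_N,\qquad\tau=p\,\alpha^0,\qquad b=(K*\tau)/\kappa.$$
Since $\int p_{X+y}\alpha^0=-b(y)$, we have $Q_1F=\alpha^0(x_1)+b(x_2)$ and $Q_2F=\alpha^0(x_2)+b(x_1)$. Also $Q_1F$ is orthogonal to $\alpha^0(x_2)$. Therefore
$$\mathbb E[Q_1FQ_2F]=\mathbb E[\alpha^0(x_1)b(x_1)]+\mathbb E[b(x_1)b(x_2)]\le\mathbb E\,\frac1z\Big(\int\tau(K*\tau)+2\int p\,(K*\tau)^2\Big).$$
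By (3.1) and the Hölder and Sobolev inequalities,
$$\mathbb E[Q_1FQ_2F]\le\beta\,\mathbb E\Big[\frac{1+C\|p\|_{d/2}}z\,\mathcal E(\tau)\Big].\tag{5.6}$$
The fraction is bounded and tends to $1$ in probability.

Now $N\tau$ is the difference of $Np\,\alpha_N$ and $L^d(\int r\alpha)\,p$. The energies of these two terms, divided by $L^{d+2}$, are
$$\mathcal E(r\alpha)\qquad\text{and}\qquad\Big(\int r\alpha\Big)^2L^{d-2}\mathcal E(p).$$
The second tends to $0$ in $L^1(\mathbb P)$, by (5.3) and (5.4).

The first tends to $\mathcal E(\nu)$ in $L^1(\mathbb P)$. To see this, approximate $g(u-v)\alpha(u)\alpha(v)$ in $L^1(\mathbb R^{2d})$ by finite sums of products of bounded, compactly supported functions of $u$ and of $v$. Apply (5.4) to each product, and use $\mathbb E[r(u)r(v)]\le C$ for the error.

Since $\mathcal D(F)\le CL^d$, equations (3.3) and (5.6) give
$$\mathbb E(\mathcal LF)^2\le\beta L^{d+2}(\mathcal E(\nu)+o(1)).\tag{5.7}$$
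For every real $\lambda$,
$$\operatorname{Var}S(\varphi_N)\ge2\lambda\,\mathbb E[\bar S(\varphi_N)\mathcal LF]-\lambda^2\,\mathbb E(\mathcal LF)^2.$$
Take $\lambda=1/(\beta L^2)$. Then (5.5) and (5.7) give (5.2). ∎

## 6. The mean density

Consider the weights $e^{h_N-\beta V_N}$, with $V$ confining and $|h_N|\le1$. Put $u_i=N^{-1/d}x_i$, $\hat\mu_N=\frac1N\sum_i\delta_{u_i}$ and $\theta=\beta N^{2/d}$.

The first lemma is the usual law of large numbers, in the form we need. In it, $\beta$ may be large and may depend on $N$.

**Lemma 6.1.** *If $\theta\to\infty$, then $\hat\mu_N\to\mu$ weakly in probability, and the variables $g(u_1-u_2)$ are uniformly integrable.*

*Proof.* We may assume $V\ge0$. The density $P$ of $(u_i)$ is proportional to $\exp(-\theta NJ+O(N))$, where
$$J=N^{-2}\sum_{i<j}g(u_i-u_j)+N^{-1}\sum_iV(u_i).$$
The Gibbs variational principle, tested with $\mu^{\otimes N}$, gives
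$$\theta N\,\mathbb EJ+\int P\log P\le\theta NI(\mu)+CN.$$
Comparison with the product density proportional to $\prod_ie^{-V(u_i)}$ gives $\int P\log P\ge-N\mathbb EJ-CN$. Hence $\limsup\mathbb EJ\le I(\mu)$. In particular, the laws of $\hat\mu_N$ are tight.

Let $I_T$ be $I$ with $g$ replaced by $\min(g,T)$. It is lower semicontinuous and increases to $I$. Moreover,
$$\mathbb EJ=\mathbb EI_T(\hat\mu_N)-\frac T{2N}+\frac{N-1}{2N}\,\mathbb E(g(u_1-u_2)-T)_+ .$$
So every limit in law $\nu$ of $\hat\mu_N$ satisfies $\mathbb EI(\nu)\le I(\mu)$, and therefore equals $\mu$. The same identity then gives
$$\limsup_N\mathbb E(g(u_1-u_2)-T)_+\le2(I(\mu)-I_T(\mu)),$$
which tends to $0$ as $T\to\infty$. ∎

Return to fixed $\beta\le\beta_0$, and assume $\Delta V\le1$. Define the mean potential
$$U=V_N+g*\rho-\min(V_N+g*\rho)\ge0.$$
The probability densities $\rho(N^{1/d}\cdot)$ are uniformly bounded and converge weakly to $\mu$. Split $g$ into a bounded Lipschitz part and a part that is small in $L^1$. This shows that
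$$N^{-2/d}U(N^{1/d}\cdot)\to\zeta\quad\text{uniformly on }\mathbb R^d.\tag{6.1}$$

**Lemma 6.2 (Poisson–Boltzmann bounds).** *For large $N$, we have $ce^{-\beta U}\le\rho\le Ce^{-\beta U}$ on $\mathbb R^d$.*

*Proof.* There is a positive random variable $\Xi$, not depending on $y$, such that
$$Np_{X'}(y)=\Xi\,e^{h_N(y)-\beta U(y)-\xi(y)},\qquad\xi(y)=\beta\sum_{j\ge2}g(y-x_j)-\beta\,g*\rho(y).\tag{6.2}$$
The expectation of the left side is $\rho(y)$.

Let $f_y=\beta(g*\eta)(y-\cdot)$. For small $\beta_0$ we have $0\le f_y\le C\ell^{-d}\le1/4$, and $[f_y]^2\le\beta\mathcal E(\eta)\le C$. Also $\eta*\xi(y)=\bar S(f_y)-f_y(x_1)$. So Theorem 2(c) gives
$$\mathbb Ee^{\pm4\eta*\xi(y)}\le C.$$
By (2.1) and (2.5), $\xi\ge\eta*\xi-C$. Since also $\mathbb E\xi(y)\le0$, we obtain
$$\mathbb Ee^{-4\xi(y)}\le C,\qquad\mathbb E|\xi(y)|\le C.\tag{6.3}$$

Choose $y_0$ with $U(y_0)=0$. Since $\Delta U\le1$, we have $\beta\,\eta*U(y_0)\le C$. Average the logarithm of (6.2) against $\eta(y_0-\cdot)$ and use Jensen's inequality:
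$$\Xi\le C\,(\eta*Np_{X'})(y_0)\,e^{\eta*\xi(y_0)}.$$
Lemma 2.3 and the Cauchy–Schwarz inequality give $\mathbb E\Xi^2\le C$. With (6.2) and (6.3), this proves the upper bound.

By Lemma 6.1, there is a point $y_1$ with $\rho(y_1)\ge c$. For $\delta>0$, Hölder's inequality gives
$$c\le C\,\mathbb E[\Xi e^{-\xi(y_1)}]\le C\delta+C\,\mathbb P(\Xi>\delta)^{1/4}.$$
So $\mathbb P(\Xi>\delta)\ge\delta'$ for some constants $\delta,\delta'>0$. By (6.3), there is a constant $T$ with $\mathbb P(\xi(y)>T)\le\delta'/2$ for all $y$. The lower bound now follows from (6.2). ∎

**Lemma 6.3.** *(a) Let $D\subset\mathcal B$ be compact. For large $N$, we have $\rho\ge c$ on $N^{1/d}D$, and every $f\in C_c^2$ supported in $N^{1/d}D$ satisfies*
$$\Big|\int f\,(\rho-\Delta V_N)\Big|\le C\|\Delta f\|_1.$$

*(b) If $\Sigma'$ is a neighbourhood of $\Sigma$, the integral of $\rho$ outside $N^{1/d}\Sigma'$ tends to $0$.*

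*Proof.* (a) Choose $\delta,c_0>0$ such that the closed $\delta$-neighbourhood of $D$ lies in $\mathcal B$ and $\Delta V\ge2c_0$ there. Let $x\in N^{1/d}D$, and work in the ball $B(x,\delta N^{1/d})$. By Lemma 6.2, there is a constant $T>0$ such that
$$\Delta U=\Delta V_N-\rho\ge c_0\quad\text{wherever }U>T.$$
The continuous function $v(y)=U(y)-c_0|y-x|^2/(2d)$ is therefore subharmonic on $\{v>T\}$. By (6.1), it is negative on the boundary of the ball for large $N$. The maximum principle gives $U(x)=v(x)\le T$.

Now $\rho\ge c$ follows from Lemma 6.2. The second claim follows from $\int f(\Delta V_N-\rho)=\int U\Delta f$.

(b) Outside $\Sigma'$, the function $\zeta$ is bounded below by a positive constant. By (6.1) and Lemma 6.2, the integral is at most $CN\int_{\mathbb R^d\setminus\Sigma'}e^{-\theta\zeta/2}$. This tends to $0$ because $e^{-\zeta}$ is integrable. ∎

## 7. Proof of Theorem 1

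First let $\varphi\in C_c^\infty$, with support in $\mathcal B$ in case (b). We show that $\operatorname{Var}Y_N(\varphi)$ has the stated limit for every sequence of weights $e^{h_N-\beta V_N}$ with $|h_N|\le1$.

The hypothesis of (5.2) holds in all three cases. In case (a), $m$ is the constant $\Delta V(u_0)$, by Lemma 6.3(a) and (2.5). In cases (b) and (c), $m=\mu$, by Lemma 6.1 and (2.5).

In cases (a) and (b), take $\nu=-\Delta\varphi$ in (5.2). The lower bound is then $\|\nabla\varphi\|^2$, which matches (5.1).

In case (c), let $\mathcal C\subset\dot H^1$ be the closed subspace of functions that are a.e. constant on $\Sigma$. The claimed limit is $\operatorname{dist}(\varphi,\mathcal C)^2$.

The right side of (5.2) equals $2\langle\varphi,g*\nu\rangle_{\dot H^1}-\|g*\nu\|_{\dot H^1}^2$. The functions $g*\nu$ allowed there form a linear space. Its orthogonal complement is $\mathcal C$, because $\mu>0$ a.e. on $\Sigma$. Optimizing over $\nu$ gives
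$$\liminf\operatorname{Var}Y_N(\varphi)\ge\operatorname{dist}(\varphi,\mathcal C)^2.$$

For the upper bound, let $\chi\in C_c^\infty$ equal a constant $c$ near $\Sigma$. By (3.6) and Lemma 6.3(b),
$$\operatorname{Var}S(\chi_N)\le2\int(\chi_N-c)^2\rho\to0.$$
Applying (5.1) to $\varphi-\chi$ gives $\limsup\operatorname{Var}Y_N(\varphi)\le\|\nabla(\varphi-\chi)\|^2$. Such functions $\chi$ are dense in $\mathcal C$, because $\Sigma$ has Lipschitz boundary. This identifies the limit in case (c).

Call the limiting variance $v$, and fix $t\in\mathbb R$. Apply (4.3) to $f=t\beta^{1/2}L^{1-d/2}\varphi_N$. Since $d\ge3$, we have $\|f\|_\infty\to0$. So the convergence just proved applies with $h_N=sf$, for each $s\in[0,1]$. The variances are uniformly bounded by Theorem 2(b). Dominated convergence gives
$$\log\mathbb Ee^{tY_N(\varphi)}\to t^2v/2.$$

Finally, Theorem 2(b) gives $\operatorname{Var}Y_N(\varphi)\le C\|\nabla\varphi\|^2$ for all $N$ and all $\varphi\in\dot H^1$. The general case follows by approximation. ∎

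## 8. Transport and the area law

In the next lemma $\beta>0$ is arbitrary, $W\in C^2$, and $e^{-\beta W}$ is integrable. For $\psi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, let $T_s=\mathrm{id}+s\psi$, where $|s|\,\|D\psi\|_\infty\le1/2$. Let $\mathbb P_s$ be the law of $(T_sx_i)_i$ under (1.1), and let $H(s)$ be its relative entropy with respect to $\mathbb P$. We write $A[v]=v\cdot Av$.

**Lemma 8.1.** *The function $H$ is $C^2$, with $H(0)=H'(0)=0$. Moreover, $H''(0)$ is the nonnegative quadratic form*
$$\mathcal Q(\psi)=\beta\,\mathbb E\sum_{i<j}D^2g(x_i-x_j)[\psi(x_i)-\psi(x_j)]+\int\big(\beta D^2W[\psi]+\operatorname{tr}((D\psi)^2)\big)\rho .$$
*It satisfies*
$$\mathcal Q(\psi)\le d\int\big(\beta|\psi|^2\Delta W+|D\psi|^2\big)\rho,\tag{8.1}$$
*and, for $f\in C_c^\infty$,*
$$\Big(\int\rho\,\psi\cdot\nabla f\Big)^2\le\mathcal Q(\psi)\operatorname{Var}S(f).\tag{8.2}$$

*Proof.* Write (1.1) as $e^{-\mathcal H}$. A change of variables gives
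$$H(s)=\mathbb E\Big[\mathcal H\big((T_sx_i)_i\big)-\mathcal H\big((x_i)_i\big)-\sum_i\log\det\big(\mathrm{Id}+sD\psi(x_i)\big)\Big].$$
For $j\le3$,
$$|\partial_s^j\,g(T_sx-T_sy)|\le C|x-y|^{2-d-j}|\psi(x)-\psi(y)|^j\le C_\psi\,g(x-y).\tag{8.3}$$
This bound is integrable under $\mathbb P$, so we may differentiate twice under the expectation. Since $H\ge0=H(0)$, we have $H'(0)=0$ and $\mathcal Q\ge0$.

Let $(e_b)$ be the standard basis. Since $g$ is harmonic away from $0$, every scalar function $\chi\in C_c^\infty$ satisfies
$$\sum_b\mathcal Q(\chi e_b)=\int(\beta\chi^2\Delta W+|\nabla\chi|^2)\rho.$$
Nonnegativity gives $\mathcal Q(\psi)\le d\sum_a\mathcal Q(\psi_ae_a)\le d\sum_{a,b}\mathcal Q(\psi_ae_b)$. This is (8.1).

Finally, the entropy inequality gives, for all real $\lambda$,
$$H(s)\ge\lambda s\int\bar S(f)\,d\mathbb P_s-\log\mathbb Ee^{\lambda s\bar S(f)}.$$
Compare the terms of order $s^2$ and optimize over $\lambda$ to get (8.2). ∎

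**Proof of Theorem 3.** Split $1_\Omega=(1_\Omega-\eta*1_\Omega)+\eta*1_\Omega$. This gives
$$[1_\Omega]^2\le\|1_\Omega-\eta*1_\Omega\|_1+\ell^2\|\nabla\eta*1_\Omega\|_\infty\|\nabla\eta*1_\Omega\|_1\le C\ell\operatorname{Per}(\Omega).$$
Theorem 2(b) gives part (a). Theorem 2(c) and Chernoff's inequality give the upper bound in (b).

For the lower bound, fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and take
$$\psi(x)=\chi(|x-a|-R)\,\frac{x-a}{|x-a|}.$$
Both $\psi$ and $D\psi$ are bounded uniformly in $R$. Their support has volume $O(R^{d-1})$. So (8.1) gives $H''(0)\le CR^{d-1}$.

We next bound $H''(s)-H''(0)$ for $|s|\le s_0$, a small constant. By (8.3) and (2.5), the pair interaction contributes at most
$$C\iint\frac{|\psi(x)-\psi(y)|^3}{|x-y|^{d+1}}\,dx\,dy\le CR^{d-1}\int\frac{\min(1,|x|)^3}{|x|^{d+1}}\,dx\le CR^{d-1}.$$
The potential and Jacobian terms also contribute $O(R^{d-1})$, since $D^2V_N$ is uniformly bounded on $N^{1/d}D$. Hence
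$$H(s)\le Cs^2R^{d-1}\qquad(|s|\le s_0).$$

Under $\mathbb P_s$, the count $S(1_B)$ has the law of $S(1_{B(a,R-s)})$ under $\mathbb P$. Its variance is $O(R^{d-1})$ by part (a). By Lemma 6.3(a), its mean is shifted by at least $c|s|R^{d-1}$, with the sign of $-s$.

Choose the appropriate sign of $s$, and take
$$|s|=C_2\big(t+R^{(d-1)/2}\big)R^{1-d}$$
with $C_2$ large. In the stated range of $t$ and $R$, we have $|s|\le s_0$. By Chebyshev's inequality, the event $A=\{\pm\bar S(1_B)\ge t\}$ satisfies $\mathbb P_s(A)\ge1/2$.

The entropy inequality $\mathbb P_s(A)\log(1/\mathbb P(A))\le H(s)+\log2$ now gives
$$\mathbb P(A)\ge\tfrac14e^{-2H(s)}\ge c\,e^{-Ct^2/R^{d-1}}.$$
Taking $t=R^{(d-1)/2}$ gives the lower bound on the variance. ∎

## 9. Proof of Theorem 4

We bound the variance from below for every potential, and compute its average over potentials. The two values agree.

We work in the variables $u_i$. In these variables the gas confined by $V+\chi$ has the form (1.1), with $\beta$ and $W$ replaced by $\theta/N$ and $N(V+\chi)$. Also $Y_N(\varphi)$ is $(\theta/N)^{1/2}$ times the centred sum $\sum_i\varphi(u_i)$.

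For $\chi\in O$, the equilibrium density of $V+\chi$ is $\mu_\chi=\mu+\Delta\chi$. Indeed, this is a probability density supported in $\Sigma$, and it leaves $\zeta$ unchanged. Fix $\varphi\in E\setminus\{0\}$, and let $v_N(\chi)=\operatorname{Var}Y_N(\varphi)$ for this gas.

**Step 1: $\liminf v_N(\chi)\ge\|\nabla\varphi\|^2$ for every $\chi\in O$.** Replacing $V$ by $V+\chi$, we may assume $\chi=0$. Let $\psi\in C_c^\infty(\mathcal B;\mathbb R^d)$ and $\mu^s=(T_s)_\#\mu$.

The pair kernel in $\mathcal Q(\psi)$ is continuous off the diagonal and bounded by $C_\psi g$. So Lemma 6.1 gives
$$\frac{\mathcal Q(\psi)}{\theta N}\longrightarrow\frac12\iint D^2g(u-v)[\psi(u)-\psi(v)]\,\mu(u)\mu(v)\,du\,dv+\int D^2V[\psi]\,\mu .$$
This limit is the second derivative of $I(\mu^s)$ at $s=0$.

Since $\mu^s$ is supported in $\{\zeta=0\}$, we have $I(\mu^s)-I(\mu)=\frac12\mathcal E(\mu^s-\mu)$. For $f\in C_c^\infty$,
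$$\int f\,(\mu^s-\mu)=\int_0^s\!\!\int\nabla f(T_tu)\cdot\psi(u)\,\mu(u)\,du\,dt\le|s|(1+O(s))\,\|\nabla f\|\,\|\mu\psi\|.$$
By duality, $\mathcal E(\mu^s-\mu)\le s^2(1+O(s))\|\mu\psi\|^2$. So the limit above is at most $\|\mu\psi\|^2$. Now (8.2) gives
$$\liminf v_N(0)\ge\frac{\big(\int\mu\,\psi\cdot\nabla\varphi\big)^2}{\|\mu\psi\|^2}.$$
Since $\mu$ is positive and continuous on $\mathcal B$, we can let $\mu\psi\to\nabla\varphi$ in $L^2$. This proves Step 1.

**Step 2: the average variance.** Differentiating the Gibbs weight gives
$$\frac d{ds}\,\mathbb E_{\chi+s\varphi}\int\varphi\,d\hat\mu_N=-v_N(\chi+s\varphi).$$
By Lemma 6.1, along any segment in $O$ parallel to $\varphi$,
$$\int_{s_1}^{s_2}v_N(\chi+s\varphi)\,ds\longrightarrow\int\varphi\,(\mu_{\chi+s_1\varphi}-\mu_{\chi+s_2\varphi})=(s_2-s_1)\|\nabla\varphi\|^2 .$$
These integrals are bounded by $2\|\varphi\|_\infty$.

Let $\Pi\subset O$ be a closed parallelepiped with an edge parallel to $\varphi$. By Fubini's theorem and dominated convergence,
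$$\int_\Pi\big(v_N-\|\nabla\varphi\|^2\big)\to0.$$
By Step 1, the negative part of the integrand tends to $0$ pointwise, and it is bounded. Hence
$$v_N\to\|\nabla\varphi\|^2\quad\text{in }L^1_{\rm loc}(O).$$

**Step 3: conclusion.** Tilting the law by $e^{sY_N(\varphi)}$ replaces $\chi$ by $\chi-s(\theta N)^{-1/2}\varphi$. By (4.3),
$$\log\mathbb E_\chi e^{Y_N(\varphi)}=\int_0^1(1-s)\,v_N\big(\chi-s(\theta N)^{-1/2}\varphi\big)\,ds.$$
By Step 2, this tends to $\frac12\|\nabla\varphi\|^2$ in $L^1_{\rm loc}(O)$.

Every subsequence therefore has a further subsequence along which, for a.e. $\chi$, this convergence holds for all $\varphi$ in a countable dense subset of $E$. By convexity of log-Laplace transforms, it then holds for all $\varphi\in E$. Along this subsequence, $d_N(\chi)\to0$ for a.e. $\chi$. Since $O$ is bounded, $d_N\to0$ in measure. ∎

## References

- [AS] S. Armstrong, S. Serfaty, *Local laws and rigidity for Coulomb gases at any temperature*, Ann. Probab. 49 (2021).
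- [BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, arXiv:1609.08582.
- [BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, *Spectral gap estimates for interacting particle systems via a Bochner-type identity*, J. Funct. Anal. 232 (2006).
- [BF] D. Brydges, P. Federbush, *Debye screening*, Comm. Math. Phys. 73 (1980).
- [BL] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.
- [BM] S. Becker, A. Menegaki, *Spectral gaps for mean-field Coulomb gases*, arXiv:2608.21215.
- [Ch] S. Chatterjee, *Rigidity of the three-dimensional hierarchical Coulomb gas*, Probab. Theory Related Fields 175 (2019).
- [CHM] D. Chafaï, A. Hardy, M. Maïda, *Concentration for Coulomb gases and Coulomb transport inequalities*, J. Funct. Anal. 275 (2018).
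- [CL] X. Chen, K. Liu, *Spectral gap of down-up walks via trickle-down: a simplified and sharpened analysis*, arXiv:2609.19514.
- [GLNW] A. Guillin, W. Liu, B. Nectoux, L. Wu, *From one particle to N particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus*, arXiv:2610.35350.
- [I] J. Imbrie, *Debye screening for jellium and other Coulomb systems*, Comm. Math. Phys. 87 (1983).
- [JLM] B. Jancovici, J. Lebowitz, G. Manificat, *Large charge fluctuations in classical Coulomb systems*, J. Stat. Phys. 72 (1993).
- [KKO] Y. Kondratiev, T. Kuna, N. Ohlerich, *Spectral gap for Glauber type dynamics for a special class of potentials*, Electron. J. Probab. 18 (2013).
- [L] T. Leblé, *The two-dimensional one-component plasma is hyperuniform*, arXiv:2104.05109.
- [LR] R. Lachièze-Rey, *From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes*, arXiv:2606.22940.
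- [LS] T. Leblé, S. Serfaty, *Fluctuations of two-dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018).
- [M] N. D. Mermin, *Crystalline order in two dimensions*, Phys. Rev. 176 (1968).
- [MY] Ph. Martin, T. Yalcin, *The charge fluctuations in classical Coulomb systems*, J. Stat. Phys. 22 (1980).
- [S1] S. Serfaty, *Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature*, Ann. Inst. H. Poincaré Probab. Statist. 59 (2023).
- [S2] S. Serfaty, *Lectures on Coulomb and Riesz gases*, arXiv:2407.21194.
- [T] E. Thoma, *A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits*, arXiv:2501.02733.
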